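# Siegel theta series on the Jacobian locus and an effective stable Schottky theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that for large $g$ there is a nonzero Siegel modular form of degree $g$, level one and weight at most $(\sqrt{20}+o(1))\sqrt g$ that vanishes on all Jacobians. We also show that every such form has weight $\gg (g/\log g)^{1/5}$, which makes effective the non-existence of stable Schottky forms. Both bounds come from studying the genus in which the theta series of even unimodular lattices of rank $n$ become linearly independent on Jacobians. For the lattices with minimum at least $\delta n$, where $0<\delta<1/18$, this genus has exact order $n^2$. These lattices carry almost all of the mass.

## §0. Introduction

The Schottky problem asks for the equations satisfied by the period matrices of compact Riemann surfaces of genus $g$. Theta series give the oldest example of such an equation. For a positive definite even unimodular lattice $L$ of rank $n$, set
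$$\theta^{(g)}(L;\tau)=\sum_{x_1,\ldots,x_g\in L}\exp\Big(\pi i\sum_{i,j}(x_i,x_j)\tau_{ij}\Big).$$
This is a Siegel modular form of degree $g$, level one and weight $n/2$. When $g=4$, the difference of the two theta series of rank 16 is a multiple of Schottky's form, which defines the closure of the Jacobian locus [15].

In genus 5 this difference no longer vanishes on Jacobians [13]. More generally, Codogni and Shepherd-Barron [3] showed that there are no stable Schottky forms: no nontrivial linear combination of theta series vanishes on the Jacobians of every genus. Let $k(g)$ be the least weight of a nonzero level one form of degree $g$ vanishing on all Jacobians. Their theorem says that $k(g)\to\infty$, but gives no rate.

In the other direction, the equations coming from the Schottky–Jung relations [7], [12] have weights that grow at least exponentially with $g$. We know of no earlier bound for $k(g)$ by a power of $g$, from above or from below.

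Here we bound $k(g)$ on both sides by powers of $g$ (Corollaries 2.3 and 5.2):
$$(g/\log g)^{1/5}\ \ll\ k(g)\ \le\ \big(\sqrt{20}+o(1)\big)\sqrt g.$$
To do so, we study the genus in which the theta series of rank $n$ become linearly independent on Jacobians. First we bound the dimension of the space of modular forms restricted to Jacobians (Proposition 2.1). From this we deduce that the genus in question is at least $(1/80-o(1))n^2$ (Theorem 2.2).

Next we find short generators for a unimodular lattice (Lemma 3.1). Using them, we show that the theta series of the lattices with minimum at least $\mu\ge4$ are independent in genus $O(n^3\mu^{-1}\log(2+n/\mu))$ (Theorem 4.1). When $\mu$ is proportional to $n$, the two bounds have the same order $n^2$ (Corollary 4.2). Finally, we allow roots, and show that all the theta series of rank $n$ are independent in genus $O(n^5\log n)$ (Theorem 5.1).

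Note that on the whole Siegel half-space, Müller [17] has shown that independence begins at a degree between $n/2$ and $3n/4$ when $n\ge24$. So restricting to Jacobians changes the order of growth. We do not determine the exact order for the family of all lattices, and hence the exact exponent of $k(g)$ remains open.

The idea of gaining derivatives by attaching handles is taken from [3], although we do not use the results of that paper. The idea of reading off Lie algebra invariants from partition functions by taking residues is due to Gaberdiel and Volpato [11].

## §1. Preliminaries

In this section we fix notation and collect the results that we quote. For lattices see [19], and for vertex algebras see [9], [16].

Throughout, $n$ is a positive multiple of 8, $\mu$ is an even integer with $2\le\mu\le n$, and implied constants are absolute unless indicated. The norm of a vector $x$ is $(x,x)$, and a root is a vector of norm 2. We write $\mathcal L(n,\mu)$ for the set of isometry classes of positive definite even unimodular lattices of rank $n$ whose nonzero vectors have norm at least $\mu$. Thus $\mathcal L(n,2)$ contains all the classes.

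For $X=(x_1,\ldots,x_g)\in L^g$, let $T(X)=((x_i,x_j))$. Let $r(L,T)$ be the number of $X$ with $T(X)=T$. The entries of $T$ are denoted by $t_{ij}$.

**Definition.** Let $\mathcal J_g$ be the set of period matrices of compact Riemann surfaces of genus $g$. Let $G(n,\mu)$ be the least $g$ for which the functions $\theta^{(g)}(L)$, $L\in\mathcal L(n,\mu)$, are linearly independent on $\mathcal J_g$.

**Remark.** The closure of $\mathcal J_{g+1}$ contains $\operatorname{diag}(\tau,\tau')$ for $\tau\in\mathcal J_g$, $\tau'\in\mathcal J_1$. Letting $\tau'\to i\infty$, we see that a relation on $\mathcal J_{g+1}$ also holds on $\mathcal J_g$. So independence holds exactly when $g\ge G(n,\mu)$. On the whole half-space, independence holds for $g\ge n$, since a Gram matrix of $L$ is represented by no other class.

Parts (a) and (b) of the following are due to Minkowski and Siegel (see [19]), and (c) is due to Freitag [8].

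**Theorem 1.1.** *Set $k=n/2$, and give each $L\in\mathcal L(n,2)$ the mass $1/|O(L)|$.*

*(a) The total mass is $\frac{|B_k|}{2k}\prod_{j=1}^{k-1}\frac{|B_{2j}|}{4j}$, where the $B_j$ are the Bernoulli numbers. Its logarithm is $\frac14n^2\log n+O(n^2)$.*

*(b) The average number of vectors of norm $2j$, weighted by mass, is*
$$\frac{(2\pi)^k\sigma_{k-1}(j)}{(k-1)!\,\zeta(k)}.$$

*(c) A nonzero level one Siegel modular form of degree $g$ and weight $w$, with $0<w<g/2$, is a linear combination of theta series of even unimodular lattices of rank $2w$.*

To expand a theta series near a degenerate curve, we use the lattice vertex algebra
$$V=V_L=\bigoplus_{x\in L}M\otimes e^x.$$
Here $M$ is the polynomial algebra in the oscillators $\alpha(-r)$, with $\alpha\in\mathfrak h=L\otimes\mathbb C$ and $r\ge1$. The oscillator $\alpha(-r)$ has weight $r$, and $e^x$ has weight $(x,x)/2$. We write $V_N$ for the subspace of weight $N$.

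The space $V$ carries a nondegenerate invariant bilinear form, normalised by $\langle\mathbf 1,\mathbf 1\rangle=1$. It pairs $V_N$ with itself, and $M\otimes e^x$ with $M\otimes e^{-x}$. For $v_1,\ldots,v_q\in V$, the correlation function
$$\langle v_1(z_1)\cdots v_q(z_q)\rangle=\langle\mathbf 1,Y(v_1,z_1)\cdots Y(v_q,z_q)\mathbf 1\rangle$$
is a rational function of the $z_i$, symmetric in the pairs $(v_i,z_i)$. For $N\in\mathbb Z_{\ge0}^g$, set
$$Z_L(N)=\sum\langle v_1(z_1)\,\bar v_1(w_1)\cdots v_g(z_g)\,\bar v_g(w_g)\rangle,$$
where $v_i$ runs over a basis of $V_{N_i}$ and $\bar v_i$ over the dual basis. We call the $i$th pair of points a *handle of weight $N_i$*. A handle of weight 0 has no effect.

We need the following formula, for which see [20].

**Theorem 1.2 (Sewing Formula).** *Fix distinct points $z_1,w_1,\ldots,z_g,w_g\in\mathbb C$. For small nonzero $\rho_1,\ldots,\rho_g$, let $\tau(\rho)$ be the period matrix of the surface obtained from the sphere by the identifications $(\zeta-z_i)(\zeta'-w_i)=\rho_i$. Then, as power series in $\rho$,*
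$$\sum_N Z_L(N)\,\rho_1^{N_1}\cdots\rho_g^{N_g}=\Phi(\rho)^n\,\theta^{(g)}(L;\tau(\rho)),$$
*where $\Phi$ does not depend on $L$.*

Consequently, if $\sum_Lc_L\theta^{(g)}(L)$ vanishes on $\mathcal J_g$, then
$$\sum_Lc_LZ_L(N)=0\quad\text{for all }N\in\mathbb Z_{\ge0}^{g}.\tag{1.1}$$

**Proposition 1.3.** *Let $X\in L^g$ and $T=T(X)$. The terms of $Z_L(N)$ with $v_i\in M\otimes e^{x_i}$ for all $i$ sum to a rational function $R_N(T)$, which depends only on $n$, $N$ and $T$. Further:*

*(a) $R_N(T)=0$ unless $t_{ii}\le2N_i$ for all $i$.*

*(b) If $t_{ii}=2N_i$ for all $i$, then*
$$R_N(T)=\prod_i\frac{(-1)^{N_i}}{(z_i-w_i)^{2N_i}}\ \prod_{i<j}\left(\frac{(z_i-z_j)(w_i-w_j)}{(z_i-w_j)(w_i-z_j)}\right)^{t_{ij}}.$$

*(c) Suppose $T$ is $h\times h$ with $t_{ii}=2d_i$. Attach further handles of weights $N_1,\ldots,N_l$ at the pairs of points $(a_s,b_s)$. Then*
$$R_{(d,N)}(T\perp0_l)=R_d(T)\,P_N(T),$$
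*where $P_N$ is a polynomial in the $t_{ij}$. Up to terms of degree less than $N_1+\cdots+N_l$, it equals*
$$\pm\prod_{s=1}^l\frac1{N_s!}\Big(\sum_{i,j}t_{ij}\,\omega_i(a_s)\,\omega_j(b_s)\Big)^{N_s},\qquad \omega_i(a)=\frac1{a-z_i}-\frac1{a-w_i}.$$

*Proof.* Let $u$ and $\bar u$ run over dual bases of $M$. The vector dual to $u\otimes e^x$ is $(-1)^{(x,x)/2}\,\bar u\otimes(e^x)^{-1}$, the inverse being taken in the twisted group algebra of $L$. So the group algebra factors cancel in pairs, and the cocycle of $L$ disappears.

What remains is evaluated by Wick's theorem. The exponentials $e^{\lambda_p}$ at the points $\zeta_p$ contribute $\prod_{p<q}(\zeta_p-\zeta_q)^{(\lambda_p,\lambda_q)}$. Each oscillator is contracted with an oscillator or with an exponential at another point. Each contraction contributes an inner product times a fixed rational function of the points. After summing over dual bases, only $n$ and the $(x_i,x_j)$ occur. This gives the first claim and (b), and (a) follows from the grading.

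In (c), the oscillators occur only at the $a_s$ and $b_s$, and there are at most $2\sum N_s$ of them. Each factor $t_{ij}$ uses two contractions with exponentials. So degree $\sum N_s$ is reached only when every oscillator has the form $\alpha(-1)$ and is contracted with an exponential. In that case $\alpha(-1)$ at the point $a$ is replaced by $(\alpha,\xi(a))$, where $\xi(a)=\sum_i\omega_i(a)x_i$. Summing over dual bases of $\operatorname{Sym}^{N_s}\mathfrak h$ gives $\pm(\xi(a_s),\xi(b_s))^{N_s}/N_s!$. $\square$

## §2. Forms of small weight vanishing on Jacobians

We begin by showing that modular forms span a fairly small space of functions on $\mathcal J_g$. As in [14], we sweep out the moduli space by curves in a Hurwitz space.

We use the Arakelov inequality [4] in the following form. Let $C$ be a smooth connected curve with Euler characteristic $\chi(C)<0$. Suppose a smooth family of genus $g$ curves over $C$ extends to a semistable family over the completion $\overline C$. Then the determinant $\lambda$ of the Hodge bundle satisfies
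$$\deg\lambda\le-\frac g2\,\chi(C).$$
A Siegel modular form of weight $k$ defines a holomorphic section of $\lambda^k$ over $\overline C$ ([6], Chapter V). If this section is nonzero, it therefore has at most $-kg\chi(C)/2$ zeros on $C$, counted with multiplicity.

This last bound holds without the semistability hypothesis. Indeed, the family becomes semistable on the finite unramified cover of $C$ that trivialises the 3-torsion of the Jacobians. Passing to this cover multiplies both sides of the bound by its degree.

**Proposition 2.1.** *Let $g\ge4$, $d=\lceil g/2\rceil+1$ and $r=2g-2+2d$. The restrictions to $\mathcal J_g$ of the level one Siegel modular forms of weight $k$ form a space of dimension at most*
$$\frac1{d!}\binom d2^{r}\binom{kgr+r}{r}.$$

*Proof.* Let $U\subset\mathbb P^r$ be the space of binary forms of degree $r$ with distinct roots. It is the complement of the discriminant hypersurface, which has degree $2r-2$. Let $\mathcal H$ be the Hurwitz space of connected covers of $\mathbb P^1$ of degree $d$ with $r$ simple branch points. These covers have genus $g$.

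Since $d\ge3$, the space $\mathcal H$ carries a universal family, and $\mathcal H\to U$ is finite and unramified [10]. Its degree $H$ is the number of conjugacy classes of $r$-tuples of transpositions that generate $S_d$ and have product 1. Conjugation acts freely on these tuples, so $H\le\binom d2^r/d!$.

Since $d\ge g/2+1$, the image of $\mathcal H$ is dense in the moduli space of curves ([1], Chapter XXI). Hence a modular form $F$ of weight $k$ defines a section $s_F$ of $\lambda^k$ on $\mathcal H$, and $s_F=0$ exactly when $F$ vanishes on $\mathcal J_g$.

Fix $b\in U$, and suppose that $s_F$ vanishes to order greater than $kgr$ at each of the $H$ points above $b$. Take a general line $\ell$ through $b$, so that $\ell\cap U$ is a sphere with $2r-2$ punctures. Let $C$ be a component of its preimage in $\mathcal H$, of degree $e$ over $\ell\cap U$. Then $-\chi(C)=e(2r-4)$.

The section $s_F$ has more than $ekgr$ zeros on $C$. This exceeds $-kg\chi(C)/2=ekg(r-2)$, so $s_F$ vanishes on $C$. Such curves cover a dense subset of $\mathcal H$, and thus $s_F=0$.

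Therefore $s_F$ is determined by its jets of order $kgr$ at $H$ points of a manifold of dimension $r$. This proves the proposition. $\square$

**Theorem 2.2.** *Fix $c<1/80$. For all sufficiently large $n$ and all $\mu\le n/18$, we have $G(n,\mu)>cn^2$.*

*Proof.* Set $k=n/2$. We first count lattices, using the argument of Conway and Thompson. We have $\sigma_{k-1}(j)\le2j^{k-1}$ and $(k-1)!\ge(k/e)^k/k$. So by Theorem 1.1 (b), the average number of nonzero vectors of norm less than $n/18$ is at most
$$2k\,(2\pi e/18)^k.$$
This tends to 0, since $2\pi e<18$. Hence $\mathcal L(n,\mu)$ carries a proportion $1-o(1)$ of the mass. Each class has mass at most 1, so Theorem 1.1 (a) gives
$$\log|\mathcal L(n,\mu)|\ge\tfrac14n^2\log n+O(n^2).$$

Now take $c>0$ and $g=\lfloor cn^2\rfloor$. In Proposition 2.1 we have $d=g/2+O(1)$ and $r=3g+O(1)$. Thus
$$\log\left(\frac1{d!}\binom d2^r\right)=\frac{11}2\,g\log g+O(g),\qquad \log\binom{kgr+r}r\le3g\log(kg)+O(g).$$
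The sum of these is at most $20c\,n^2\log n+O(n^2)$. Since $20c<1/4$, for large $n$ the number of lattices exceeds the dimension of the space in which their restricted theta series lie. So these series are dependent on $\mathcal J_g$. $\square$

**Corollary 2.3.** *As $g\to\infty$, we have $k(g)\le(\sqrt{20}+o(1))\sqrt g$.*

*Proof.* Fix $0<c<1/80$, and let $n$ be the least multiple of 8 with $cn^2\ge g$. For large $g$, Theorem 2.2 gives a nontrivial combination of theta series of rank $n$ vanishing on $\mathcal J_g$. It is a nonzero modular form since $g\ge n$. Its weight is $n/2=\frac12\sqrt{g/c}+O(1)$. Now let $c\to1/80$. $\square$

## §3. Short generators and a first nonzero Fourier coefficient

To bound $G(n,\mu)$ from above, we need a nonzero Fourier coefficient whose index has small entries. For the rest of the paper, set
$$A=e\Big(1+\frac n\mu\Big),\qquad y=\frac{72}\pi\log A,\qquad B=\lfloor ny\rfloor,\qquad h=9n.$$
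In the next proof, the count of vectors is the polynomial argument of [5], which was applied to integral lattices in [18]. The use of Gaussian measures follows [2].

**Lemma 3.1.** *Every $L\in\mathcal L(n,\mu)$ is generated by $h$ vectors of norm at most $B$.*

*Proof.* For $x\in L$ of norm $t>0$, consider the polynomial $\prod_{j=-t}^{t-1}((x,v)-j)$ in $v$. It is nonzero at $v=x$, and vanishes at all other lattice vectors of norm $t$. So these polynomials are linearly independent. Hence for $t\ge\mu$, the lattice $L$ has at most $\binom{n+2t}{2t}\le A^{2t}$ vectors of norm $t$. Writing $\varrho_u(S)=\sum_{x\in S}e^{-\pi u(x,x)}$, we get
$$\varrho_{y/2}(L)\le1+\sum_{t\ge2}A^{-34t}<1.01.$$

Choose $x\in L$ at random, with probability proportional to $e^{-\pi(x,x)/y}$. By Poisson summation, the expectation of $e^{2\pi i(x,z)}$ is
$$f(z)=\varrho_y(L+z)/\varrho_y(L).$$
Poisson summation also gives $\varrho_u(L+z)\le\varrho_u(L)$ for all $u>0$. So if $z$ has distance at least $\sqrt2/6$ from $L$, then
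$$f(z)\le e^{-\pi y/36}\,\varrho_{y/2}(L+z)\le1.01\,A^{-2}<\tfrac14.\tag{3.1}$$
Similarly,
$$\operatorname{Prob}\big((x,x)>B\big)\le e^{-\pi n/2}\,\frac{\varrho_{1/(2y)}(L)}{\varrho_{1/y}(L)}=e^{-\pi n/2}\,2^{n/2}\,\frac{\varrho_{2y}(L)}{\varrho_y(L)}<(0.3)^n.\tag{3.2}$$

We claim that for each prime $p$, the vector $x$ lies in a given proper subspace of $L/pL$ with probability at most $5/8$. We may assume the subspace is defined by $(x,w)\equiv0\pmod p$ with $w\in L\setminus pL$. The probability is then the average of $f$ over the group $\Gamma\subset(L\otimes\mathbb R)/L$ generated by $w/p$.

The group $\Gamma$ contains a point $z_0$ at distance at least $\sqrt2/3$ from $L$. Indeed, if $w/p$ has a representative shorter than this, some multiple of that representative has length between $\sqrt2/3$ and $2\sqrt2/3$, while nonzero lattice vectors have length at least $\sqrt2$. Let $S$ be the set of points of $\Gamma$ at distance less than $\sqrt2/6$ from $L$. Then $S$ and $S+z_0$ are disjoint, so $|S|\le p/2$. By (3.1), the average of $f$ is at most $\frac12+\frac18$, as claimed.

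By the claim and (3.2), the vectors of norm at most $B$ span $L/2L$. So $n$ of them generate a sublattice $K$ of finite index. This index is at most $B^{n/2}$ by Hadamard's inequality. As $B\le23n^2\le4^n$, at most $n^2$ primes divide the index.

Now choose $8n$ independent random vectors. Until they span $L/pL$, each one enlarges the span with probability at least $3/8$. So the probability that they fail to span $L/pL$ is at most that of fewer than $n$ successes in $8n$ trials with success probability $3/8$. By Markov's inequality this is at most $2^n(13/16)^{8n}<(0.4)^n$.

For $n\ge8$ we have $8n(0.3)^n+n^2(0.4)^n<1$. So there is a choice in which all $8n$ vectors have norm at most $B$, and they span $L/pL$ for every $p$ dividing $[L:K]$. Together with a basis of $K$, they generate $L$. $\square$

**Proposition 3.2.** *Let $c_L$, $L\in\mathcal L(n,\mu)$, be complex numbers, not all zero. For $h\times h$ matrices $T$, set $a(T)=\sum_Lc_Lr(L,T)$. Fix distinct points $z_1,w_1,\ldots,z_h,w_h$. Then there is some $d\in\mathbb Z_{\ge0}^h$ with the following properties.*

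*(a) If $t_{ii}\le2d_i$ for all $i$, with strict inequality for some $i$, then $a(T)=0$.*

*(b) The linear functional*
$$\Lambda(P)=\sum_Ta(T)R_d(T)P(T),$$
*on polynomials $P$ in the $t_{ij}$ with $i<j$, is nonzero.*

*(c) If $t^\nu=\prod_{i<j}t_{ij}^{\nu_{ij}}$ has least degree among the monomials with $\Lambda(t^\nu)\ne0$, then every $\nu_{ij}\le2B$.*

*Proof.* Take $L$ with $c_L\neq0$, and let $T_0$ be the Gram matrix of the generators given by Lemma 3.1. Vectors of $L'$ with Gram matrix $T_0$ generate a sublattice isometric to $L$. This sublattice is all of $L'$, as both lattices are unimodular of rank $n$. Hence $a(T_0)=c_Lr(L,T_0)\ne0$.

Consider the diagonals of those $T$ with $a(T)\neq0$ and all $t_{ii}\le B$. Let $2d$ be minimal among them for the componentwise order. This gives (a).

By (a) and Proposition 1.3 (a), only matrices with diagonal $2d$ contribute to $\Lambda$. They form a finite set, and their entries are integers with $|t_{ij}|\le B$. On this set $R_d(T)\ne0$ by Proposition 1.3 (b), and every function on it is given by a polynomial. This gives (b).

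If some $\nu_{ij}>2B$, reduce $t^\nu$ modulo $\prod_{u=-B}^{B}(t_{ij}-u)$. We obtain a polynomial of smaller degree with the same value under $\Lambda$, a contradiction. This gives (c). $\square$

## §4. Lattices without roots

A handle of weight less than $\mu/2$ carries no nonzero lattice vector, so it acts only as a differential operator. When $\mu$ is large, a single handle therefore supplies many derivatives.

**Theorem 4.1.** *For $\mu\ge4$,*
$$G(n,\mu)\le h+\binom h2\left\lceil\frac{2B}{\mu/2-1}\right\rceil\ \ll\ \frac{n^3}\mu\log\Big(2+\frac n\mu\Big).$$

*Proof.* Let $g$ be the middle expression. Suppose a nontrivial combination $\sum c_L\theta^{(g)}(L)$, with $L\in\mathcal L(n,\mu)$, vanishes on $\mathcal J_g$. Take $d$, $\Lambda$ and $t^\nu$ as in Proposition 3.2, and let $m$ be the degree of $t^\nu$.

Write each $\nu_{ij}$ as a sum of at most $\lceil 2B/(\mu/2-1)\rceil$ positive integers less than $\mu/2$. This gives
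$$t^\nu=\prod_{s=1}^lt_{i_sj_s}^{N_s},\qquad 0<N_s<\mu/2,\qquad\sum_sN_s=m,\qquad h+l\le g.$$
We apply (1.1) with the weights $(d,N_1,\ldots,N_l,0,\ldots,0)$. By Proposition 1.3 (a), the lattice vector on a handle of weight $N_s$ has norm less than $\mu$, so it is 0. Using Propositions 3.2 (a) and 1.3 (c), we get
$$0=\sum_Ta(T)\,R_{(d,N)}(T\perp0_l)=\Lambda(P_N).$$

Since $\Lambda$ annihilates all polynomials of degree less than $m$, it follows that
$$\Lambda\left(\prod_{s=1}^l\Big(\sum_{i,j}t_{ij}\,\omega_i(a_s)\,\omega_j(b_s)\Big)^{N_s}\right)=0,$$
where $t_{ji}=t_{ij}$ and $t_{ii}=2d_i$. This is an identity of rational functions of the $a_s$ and $b_s$. Multiply it by
$$\prod_s(a_s-z_{i_s})^{N_s}(b_s-z_{j_s})^{N_s},$$
and let $a_s\to z_{i_s}$ and $b_s\to z_{j_s}$. We obtain $\Lambda(t^\nu)=0$, a contradiction. $\square$

Combining this with Theorem 2.2 gives the following.

**Corollary 4.2.** *Fix $0<\delta<1/18$. For large $n$ and $\delta n\le\mu\le n/18$, the set $\mathcal L(n,\mu)$ carries a proportion $1-o(1)$ of the total mass, and*
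$$\Big(\frac1{80}-o(1)\Big)n^2\le G(n,\mu)\ll_\delta n^2.$$

## §5. Lattices with roots

When $L$ has roots, even a handle of weight 1 carries lattice vectors. We remove them by using further handles to project onto a Cartan subalgebra.

We recall some standard facts (see [9], [16]). The space $\mathfrak g=V_1$ is a reductive Lie algebra, with bracket $[u,v]=u_0v$. It has Cartan subalgebra $\mathfrak h$, and its roots are the roots of $L$. The formula $u_1v=(u,v)\mathbf 1$ defines a nondegenerate invariant form on $\mathfrak g$ extending that on $\mathfrak h$, and $\langle u,v\rangle=-(u,v)$. So a handle of weight 1 inserts $-\Omega$, where
$$\Omega=\sum_au^a\otimes u_a$$
for bases $u^a$, $u_a$ of $\mathfrak g$ that are dual under $(\ ,\ )$.

Each $u\in\mathfrak g$ acts on $V$ by its zero mode $u_0$. In particular, $\alpha\in\mathfrak h$ acts on $M\otimes e^x$ by the scalar $(\alpha,x)$. The automorphisms $\exp(u_0)$ preserve the grading, the bilinear form and the correlation functions. Finally, for $u\in\mathfrak g$, $v\in V$ and $j\ge0$,
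$$\operatorname{Res}_{a=z}\,(a-z)^j\,\langle u(a)\,v(z)\cdots\rangle=\langle(u_jv)(z)\cdots\rangle.\tag{5.1}$$

**Theorem 5.1.** *We have $G(n,2)\ll n^5\log n$. In particular, any two non-isometric even unimodular lattices of rank $n$ have different theta series on $\mathcal J_g$ once $g\ge Cn^5\log n$, where $C$ is an absolute constant.*

*Proof.* Take $\mu=2$, so that $B\ll n\log n$. Set
$$m_0=2B\binom h2,\qquad g=h+(8n^2+1)m_0.$$
Then $g\ll n^5\log n$. Suppose a nontrivial combination $\sum c_L\theta^{(g)}(L)$ vanishes on $\mathcal J_g$. We consider only lattices with $c_L\ne0$, and let $D$ be the largest number of roots of such a lattice. By the classification of root systems, $D\le n\max(30,2n-2)\le4n^2$.

We first construct the projection. For $S\in\mathfrak g$, define $e_j(S)$ and $Q(S)$ by
$$\det(1-t\operatorname{ad}S)=\sum_je_j(S)t^j,\qquad Q(S)=\sum_{j=0}^De_j(S)(\operatorname{ad}S)^{D-j}.$$
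By Newton's identities, $e_j(S)$ is a polynomial in the traces $\operatorname{tr}(\operatorname{ad}S)^i$, $i\ge1$, with coefficients independent of $L$.

Suppose $L$ has $D'$ roots and $S\in\mathfrak h$. Then $Q(S)=q(\operatorname{ad}S)$, where
$$q(t)=t^{D-D'}\prod_\alpha\big(t-(\alpha,S)\big)$$
and $\alpha$ runs over the roots. So $Q(S)$ annihilates every root space, and acts on $\mathfrak h$ by $q(0)=e_D(S)$. With $\pi$ the orthogonal projection onto $\mathfrak h$, we therefore have
$$Q(S)=e_D(S)\,\pi\qquad(S\in\mathfrak h).\tag{5.2}$$
Also, the polynomial $e_D$ is nonzero exactly when $D'=D$.

Now take any $d\in\mathbb Z_{\ge0}^h$, and any monomial $P=t_{i_1j_1}\cdots t_{i_mj_m}$ with $i_s<j_s$ and $m\le m_0$. For $u\in\mathfrak g$, write $u^{[i]}$ for the action of $u_0$ on the vector $v_i$ in the definition of $Z_L(d)$. Let $W_L(S)$ be the result of inserting into $Z_L(d)$ the operator
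$$e_D(S)^{m_0-m}\prod_{s=1}^m\Big(\sum_a\big(Q(S)u^a\big)^{[i_s]}\,(u_a)^{[j_s]}\Big).$$
Then $W_L(S)$ is a homogeneous polynomial in $S$ of degree $Dm_0$. It is invariant under the adjoint group, by the invariance of $\Omega$, of the bilinear form and of the correlation functions.

For $S\in\mathfrak h$, (5.2) shows that the operator acts on the terms belonging to $X\in L^h$ by the scalar $e_D(S)^{m_0}P(T(X))$. Hence
$$W_L(S)=e_D(S)^{m_0}\sum_Tr(L,T)R_d(T)P(T).\tag{5.3}$$
Both sides are invariant, and the conjugates of $\mathfrak h$ are dense in $\mathfrak g$. So (5.3) holds for all $S\in\mathfrak g$.

Next we average over $S$. Let $\mathfrak k$ be the compact real form of $\mathfrak g$ containing $i(L\otimes\mathbb R)$. On $i\mathfrak k$ the form $(\ ,\ )$ is positive definite and $e_D$ is real. Let $S$ be a standard Gaussian vector in $i\mathfrak k$, and set
$$\gamma_L=\mathbb E\,e_D(S)^{m_0}.$$
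This number does not depend on $d$ or $P$. Since $m_0$ is even, $\gamma_L>0$ when $L$ has $D$ roots.

We claim that $\sum_Lc_L\,\mathbb E\,W_L(S)=0$. Expand $Q(S)$ and $e_D(S)$ by Newton's identities, and write each trace as
$$\sum_a\big((\operatorname{ad}S)^iu^a,u_a\big).$$
Each resulting term contains $Dm_0$ copies of $S$ and at most $Dm_0+m$ copies of $\Omega$. Taking the Gaussian expectation sums over the pairings of the copies of $S$, with each pair replaced by $\Omega$.

Thus $\mathbb E\,W_L(S)$ is a linear combination of terms, with coefficients independent of $L$, each containing
$$l\le(2D+1)m_0\le g-h$$
copies of $\Omega$. In such a term, the $2l$ elements of $\mathfrak g$ are combined by brackets, by the form $(\ ,\ )$, and by zero modes acting on the $v_i$. By (5.1), each of these operations is a residue.

So, up to the sign $(-1)^l$, each term is obtained from $Z_L(d,1,\ldots,1)$, with $l$ handles of weight 1, by a sequence of residues that does not depend on $L$. The claim now follows from (1.1).

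Set $a(T)=\sum_Lc_L\gamma_L\,r(L,T)$. By the claim and (5.3),
$$\sum_Ta(T)R_d(T)P(T)=0$$
for every $d$ and every monomial $P$ of degree at most $m_0$. But the numbers $c_L\gamma_L$ are not all zero. Applied to them, Proposition 3.2 gives some $d$ and a monomial of degree at most $2B\binom h2=m_0$ for which this sum is nonzero. This contradiction proves the theorem. $\square$

**Corollary 5.2.** *We have $k(g)\gg(g/\log g)^{1/5}$.*

*Proof.* Let $F\neq0$ have degree $g$ and weight $k$, and suppose it vanishes on $\mathcal J_g$. Then $F$ is not constant, so $k>0$. We may assume $k<g/2$. By Theorem 1.1 (c), $F$ is a combination of theta series of rank $2k$. Hence
$$g<G(2k,2)\ll k^5\log g.\qquad\square$$

**Remark.** In [3] it is stated that each added handle gains one order of vanishing. Together with Proposition 3.2, this would replace $n^5$ by $n^3$ in Theorem 5.1. In our expansion, however, a handle of weight 1 contributes a sum over roots as well as a derivative. We can discard this sum only through the projection above, and so we claim only the weaker bound.
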